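\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{theoremA}{Theorem A}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{question}[subsubsection]{Question}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\barBun}{\overline{\mathrm{Bun}}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\add}{\mathrm{add}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\Fc}{\mathfrak{c}}
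\newcommand{\Fsl}{\mathfrak{sl}}
\newcommand{\nX}{\check{\mathfrak{n}}_X}
\newcommand{\gp}{\mathfrak{g}/\mathfrak{p}}

\begin{document}

\title[Monodromy and the dual group of a spherical variety]{Monodromy and the dual group for the horospherical degeneration of a spherical variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The horospherical contraction of an affine spherical variety $X$ induces a degeneration of the space of quasimaps from a curve to $X$. If $X$ is a reductive group, this is the principal Drinfeld-Lafforgue-Vinberg degeneration of the moduli stack of bundles, whose nearby cycles were described by Schieder in terms of Picard-Lefschetz oscillators.

We determine the action of the Lefschetz-$\Fsl_2$ on the associated graded of the nearby cycles for every affine spherical variety with connected generic Borel stabilizer, with no restriction on its singularities or on its dual group. The associated graded is freely generated, under collision of points on the curve, by a graded vector space on which the monodromy has Jordan blocks of size at most two. There is exactly one block of size two for each positive root of the Gaitsgory-Nadler dual group $\check G_X$, and there are no others. The root system of $\check G_X$ can therefore be read off from the monodromy of a single sheaf.
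\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Context and overview}

Let $C$ be a smooth connected complex projective curve and let $G$ be a reductive group. The Vinberg semigroup gives rise to a one-parameter degeneration of $\Bun_G$. In \cite{Sch1} and \cite{Sch3}, Schieder computed the associated graded of the monodromy filtration on its nearby cycles. Each positive root of the Langlands dual group $\check G$ contributes one copy of the standard representation of the Lefschetz-$\Fsl_2$, and the whole sheaf is assembled from exterior powers of these copies, the \emph{Picard-Lefschetz oscillators}. A guiding aim of \cite{Sch3} is to see the dual side directly in the geometry of this degeneration. The question about Vinberg fusion raised there was answered in \cite{FKM}. Related nearby cycles were studied by Campbell \cite{Ca} and Chen \cite{Ch}.

From the standpoint of the relative Langlands program (\cite{SV}, \cite{BZSV}), a group is just one example of an affine spherical variety $X$, and the Vinberg degeneration is an example of the horospherical contraction. Gaitsgory and Nadler \cite{GN} attached to any such $X$ a reductive subgroup $\check G_X \subset \check G$. Their construction is Tannakian. Its fiber functor takes nearby cycles along the horospherical contraction and then discards all constituents except those of the simplest kind. In the group case, the Picard-Lefschetz oscillators are among the discarded constituents.

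The present article describes the discarded constituents for spherical varieties, and shows that their monodromy is governed by the roots of $\check G_X$. The closest earlier result beyond the group case is due to Sakellaridis and Wang \cite{SW}. For a class of spherical varieties with $\check G_X = \check G$ they compute the stalks of the nearby cycles in the Grothendieck group and relate them to $L$-factors, giving a geometric counterpart of formulas of Sakellaridis \cite{Sak}. We make no assumption on $\check G_X$, and we describe the constituents of the sheaf together with the monodromy.

\subsection{The horospherical degeneration}

Let $X$ be an affine spherical $G$-variety, possibly singular. We assume throughout that \emph{the stabilizer in a Borel subgroup of a general point of $X$ is connected}.

Attached to $X$ are a parabolic subgroup $P$, a quotient torus $A$ of $P$, and a monoid $\Fc$ of cocharacters of $A$. The dual torus $\check A$ is a maximal torus of $\check G_X$. Let $M$ be the stack of maps $C \to X/G$ which generically land in the open $G$-orbit. It is the general fiber of a family $\CM \to \BA^1$. A point of the special fiber $\CM_0$ has a \emph{defect}, which is a $\Fc$-valued divisor on $C$. Writing $\CA^\lambda$ for the space of such divisors of degree $\lambda$, the closure of the locus where the defect has degree $\lambda$ is the image of a finite map
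$$\bar f_\lambda : \ \barBun_{P^-} \underset{\Bun_A}{\times} \CA^\lambda \ \longrightarrow \ \CM_0 \, .$$

\subsection{Main theorem about nearby cycles}

A representation $E$ of $\Fsl_2$ graded by $\Fc \smallsetminus \{0\}$ and by a parity generates perverse sheaves $\CF^\lambda(E)$ on the spaces $\CA^\lambda$: one takes external exterior powers of its even part and external symmetric powers of its odd part. Let $V$ be the standard representation of $\Fsl_2$, and let $\nX$ be the sum of the positive root spaces of $\check G_X$, regarded as even.

\begin{theoremA}
The monodromy on $\Psi(\IC_M)$ is unipotent. There is a graded vector space $S_X$, with trivial action of $\Fsl_2$, and an isomorphism
$$\gr \Psi(\IC_M) \ \cong \ \bigoplus_{\lambda \in \Fc} \bar f_{\lambda,*} \Bigl( \IC_{\barBun_{P^-}} \underset{\Bun_A}{\boxtimes} \CF^\lambda \bigl( (\nX \otimes V) \oplus S_X \bigr) \Bigr)$$
of representations of the Lefschetz-$\Fsl_2$.
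\end{theoremA}

Thus all of the monodromy comes from the Picard-Lefschetz oscillators of the root system of $\check G_X$, however singular $X$ may be. If $X$ is a group, the main theorem of \cite{Sch3} is this statement with $S_X = 0$.

The proof in \cite{Sch3} starts from explicit formulas for the cohomology of Zastava spaces. We use no such formulas and no classification of spherical varieties. We instead allow a pole of large order at one point of the curve. This has two effects. It multiplies the generating series of the stalks of the nearby cycles by a character of $\check G_X$, and it turns the local models into cones. The second effect bounds the weights of the generators from above, and the Lefschetz-$\Fsl_2$ then bounds them from below. The generators of top weight are counted by the inverse of the character, which tends to the Weyl denominator as the order of the pole grows.

The theorem has the following limits. The group $\check G_X$ is that of \cite{GN}, whose main result we use; we do not compare it with the combinatorial dual group of \cite{SV} and \cite{KS}. The space $S_X$ does not affect the monodromy, and we characterize it only through an Euler product. Varieties with disconnected generic Borel stabilizer, such as $\mathrm{O}_n \backslash \mathrm{GL}_n$, are not treated.

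\subsection{Structure of the article}

Section \ref{recollections} recalls the degeneration, its stratification, and the result of \cite{GN} that we need. Section \ref{statements} gives the precise form of Theorem A. Section \ref{local} sets up the local models and two contracting actions on them. Section \ref{proof} contains the proof and ends with a question about $S_X$.

\subsection{Conventions and notation}

\subsubsection{Sheaves}
We work over $\BC$, with constructible sheaves of complex vector spaces. The IC-sheaf of a reducible space is the sum of the IC-sheaves of its components. Weights refer to mixed Hodge modules \cite{Sai}. We adjoin a square root of the Tate twist and give IC-sheaves weight $0$. The weights on the stalks of a pure Hodge module depend only on its weight and its underlying perverse sheaf, because the maps between the perverse sheaves underlying two modules of equal weight form a Hodge structure of weight $0$. We therefore state isomorphisms for perverse sheaves only. Shifts in smooth pullbacks are omitted.

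\subsubsection{Parts along strata}
Let $K$ be a perverse sheaf on a stratified space which is semisimple locally in the smooth topology. The \emph{part of $K$ along a stratum} is the restriction to that stratum of the sum of those constituents whose support has its generic point there. Its formation commutes with smooth pullback, and $K$ is the direct sum of the intermediate extensions of its parts.

\section{Recollections -- The horospherical degeneration}
\label{recollections}

\subsection{Spherical varieties}

\subsubsection{The open Borel orbit}
Let $G$ be connected reductive with simply connected derived group. It acts on the right on the normal affine spherical variety $X$. Write $\BC[X] = \bigoplus_{\chi \in \Gamma} V_\chi$, where $\Gamma$ is the monoid of highest weights for a Borel subgroup $B$. Let $X^\circ \subset X^\bullet$ be the open orbits of $B$ and of $G$, and let $P \supset B$ be the stabilizer of $X^\circ$, with unipotent radical $U$.

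By the local structure theorem \cite{BLV} we may choose $x_0 \in X^\circ$, a Levi subgroup $L \subset P$, and a maximal torus $T \subset L \cap B$ such that the stabilizer $L_0$ of $x_0$ in $P$ satisfies $[L,L] \subset L_0 \subset L$. Put $A = L/L_0$ and $\Lambda = X_*(A)$. The monoid $\Gamma$ generates $X^*(A)$ and contains a weight which is positive on all coroots of $U$. We set
$$\overline A = \Spec \BC[\Gamma] \, , \qquad \Fc = \{ \lambda \in \Lambda : \langle \chi, \lambda \rangle \geq 0 \text{ for all } \chi \in \Gamma \} \, .$$
The monoid $\Fc$ is strictly convex, and we use it to order $\Lambda$.

Our standing assumption says that $L_0$ is connected. We may thus fix a splitting $A \subset T$ of the map $T \to A$. The group $AU$ then acts simply transitively on $X^\circ$.

Let $\Lambda_P^{pos}$ be the monoid generated by the images of the positive coroots in $X_*(L/[L,L])$. Projection to $\Lambda$ gives a map $\Lambda_P^{pos} \to \Fc$, written $\beta \mapsto \bar\beta$. It has finite fibers, and $\bar\beta \neq 0$ for $\beta \neq 0$.

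\subsubsection{The family}
Fix a regular dominant cocharacter $\gamma$ of $T$. The \emph{horospherical degeneration} \cite{Po} is the flat family
$$\CX \ = \ \Spec \bigoplus_{\chi \in \Gamma} \ \bigoplus_{n \geq \langle \chi, \gamma \rangle} V_\chi \, t^n \ \longrightarrow \ \BA^1 = \Spec \BC[t] \, .$$
Over $\BG_m$ it equals $X \times \BG_m$. The special fiber is the spectrum of $\bigoplus V_\chi$ with the Cartan product. The highest weight vectors of the spaces $V_\chi t^{\langle \chi, \gamma \rangle}$ define a map $\CX \to \overline A$. The section $x_0(t) = (x_0 \gamma(t)^{-1}, t)$ extends to $\BA^1$ and identifies the preimage $\CX^\circ$ of $A$ with $\BA^1 \times AU$. The open subset $\CX^\bullet = \CX^\circ G$ is the union of the open orbits of the fibers.

\subsection{The degeneration of the space of quasimaps}

\subsubsection{Definition}
The stack $\CM$ classifies a point $t \in \BA^1$, a $G$-bundle on $C$, and a section of the associated $\CX_t$-bundle which generically lies in $\CX^\bullet$. Over $\BG_m$ it equals $M \times \BG_m$. The \emph{defect-free locus}, where the section lies in $\CX^\bullet$ everywhere, is open and is smooth over $\BA^1$.

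Fix $x \in C$. Allowing the section to have a pole at $x$ gives an ind-stack $\CM_x$, with fibers $M_x$ over $1$ and $\CM_{x,0}$ over $0$. All sheaves below are supported on closed substacks where the order of the pole is bounded. The Hecke functors at $x$, written $K \mapsto K * W$ for representations $W$ of $\check G$, act on these stacks and commute with nearby cycles.

\subsubsection{Spaces of divisors}
Let $\CA = \bigsqcup_{\lambda \in \Fc} \CA^\lambda$ be the scheme of maps $C \to \overline A / A$ which generically land in the open point; see \cite{SW}. Its points are the $\Fc$-valued divisors. Addition $\add : \CA^\lambda \times \CA^\mu \to \CA^{\lambda + \mu}$ is finite, and it is \'etale on the locus of disjoint divisors. We write $\CA_x = \bigsqcup_{\lambda \in \Lambda} \CA_x^\lambda$ for the version in which the coefficient at $x$ is an arbitrary element of $\Lambda$. These spaces map to $\Bun_A$ by $D \mapsto \CO(-D)$.

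\subsubsection{The defect stratification}
A point of $\CM_0$ is a $G$-bundle $F$ with non-zero maps $(V_\chi)_F \to \CO_C$, for $\chi \in \Gamma$, which satisfy the Pl\"ucker relations. Their images are the sheaves $\CO(-\langle \chi, D \rangle)$ for a unique $D \in \CA$, the \emph{defect}. The surjections onto these images define a reduction of $F$ to the opposite parabolic $P^-$.

Conversely, composing the Pl\"ucker maps of Drinfeld's compactification \cite{BG} with the inclusions $\CO(-\langle \chi, D \rangle) \subset \CO_C$ gives a finite map
$$\bar f_\lambda : \ \barBun_{P^-} \underset{\Bun_A}{\times} \CA^\lambda \ \longrightarrow \ \CM_0 \, .$$
It maps $\Bun_{P^-} \times_{\Bun_A} \CA^\lambda$ homeomorphically onto the stratum where the defect has degree $\lambda$, and it maps the complement to strata of larger degree. The same holds for $\CM_{x,0}$ and $\CA_x^\lambda$. Compare \cite{GN}, and \cite{Sch2} for the group case.

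\subsection{The dual group}

\subsubsection{Types}
\label{types}
Let $z$ be a coordinate at $x$. A point of $M_x$ has \emph{type} $\theta \in \Lambda$ if its germ at $x$ lies in $x_0 z^\theta G[[z]]$.

We call $\theta$ \emph{negative} if it lifts to a rational cocharacter of the center of $L$ which is strictly negative on the roots of $U$. We call it \emph{special} if there is an integral such lift. The special elements span $\Lambda \otimes \mathbb{Q}$ and are closed under addition. If $\theta$ is special and $\lambda \in \Lambda$, then $n\theta + \lambda$ is negative for $n \gg 0$.

On a germ of negative type $\theta$, the smallest order of vanishing of a function in $V_\chi$ is $\langle \chi, \theta \rangle$, as one sees on weight vectors. Hence a germ has at most one negative type.

Let $\IC^\theta$ be the IC-sheaf of the closure of the locus of type $\theta$. Write $\IC^\theta = \IC^\theta_\bullet \oplus \IC^\theta_\partial$, where $\IC^\theta_\bullet$ collects the components on which a general section maps $C \smallsetminus x$ into $X^\bullet$. We will see in Subsection \ref{interplay} that $\IC^0 = \IC_M$.

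\subsubsection{The theorem of Gaitsgory and Nadler}
In \cite{GN}, the category generated by the Hecke transforms of $\IC^0_\bullet$ is identified with the representations of a group $\check G_X$. Its irreducible objects are of the form $\IC^\theta_\bullet$, and the truncated nearby cycles functor corresponds to restriction to a maximal torus. We need only the following numerical consequence.

\begin{theorem}[Gaitsgory-Nadler]
\label{GN}
There is a connected reductive subgroup $\check G_X \subset \check G$, whose maximal torus has character lattice $\Lambda$, with the following property. Suppose that $\IC^\theta_\bullet$ occurs in a Hecke transform of $\IC^0_\bullet$. Let $m_\theta(\nu)$ be the multiplicity, in the nearby cycles of $\IC^\theta_\bullet$, of the IC-sheaf of the closure of the locus with defect $\nu x$. Then
$$m_\theta \ = \ \sum_{\nu \in \Lambda} m_\theta(\nu) \, e^\nu$$
is the character of an irreducible representation of $\check G_X$.
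\end{theorem}

Under our assumption the generic stabilizers in $G$ of $X$ and of its contraction are connected, so that all quasimaps are untwisted in the sense of \cite{GN}. The point $x$ is allowed to move in \cite{GN}. This makes no difference, by property (Y2) below.

\section{Statements -- Main theorem about nearby cycles}
\label{statements}

\subsection{Recollections about nearby cycles}
\label{nearby}

All our families over $\BA^1$ are trivialized over $\BG_m$. For a perverse sheaf $K$ on the fiber over $1$, we let $\Psi(K)$ be the full nearby cycles of the corresponding constant family. This is a perverse sheaf on the special fiber.

The logarithm $N$ of the unipotent part of the monodromy defines the monodromy filtration. The associated graded $\gr \Psi(K) = \bigoplus_w \gr_w \Psi(K)$ is a representation of the \emph{Lefschetz-$\Fsl_2$}, with lowering operator $N$ and with Cartan weight $w$ on $\gr_w$. If $K$ is an IC-sheaf, then $\gr_w \Psi(K)$ is pure of weight $w$, and hence semisimple \cite{Sai}. For a fiber product of two families over $\BA^1$ one has $\gr \Psi(K \boxtimes K') = \gr \Psi(K) \boxtimes \gr \Psi(K')$, compatibly with $\Fsl_2$; see \cite[Sec. 5]{BB}.

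\subsection{Oscillators}

For a vector space $E$, let $\Lambda^{(n)}(E)$ and $\Sym^{(n)}(E)$ be the anti-invariants and the invariants of $S_n$ in the pushforward of the constant sheaf $E^{\otimes n}[n]$ along $C^n \to C^{(n)}$. These are semisimple perverse sheaves.

Now let $E = \bigoplus_{\mu \in \Fc \smallsetminus 0} (E_+^\mu \oplus E_-^\mu)$ be a sum of finite-dimensional representations of $\Fsl_2$. We call $E_+$ even and $E_-$ odd. Define
$$\CF^\lambda(E) \ = \ \bigoplus_{\sum (n_\mu + n'_\mu) \mu = \lambda} \add_* \, \underset{\mu}{\boxtimes} \Bigl( \Lambda^{(n_\mu)}(E_+^\mu) \boxtimes \Sym^{(n'_\mu)}(E_-^\mu) \Bigr) \, ,$$
where $\add$ sends $(D_\mu, D'_\mu)_\mu$ to $\sum \mu \, (D_\mu + D'_\mu) \in \CA^\lambda$. For $E = E_+ = \check{\mathfrak n} \otimes V$ these are the Picard-Lefschetz oscillators of \cite{Sch3}.

\subsection{The main theorem}

We write $\boxtimes_{\Bun_A}$ for the restriction of an external product to the fiber product, shifted by $[-\dim \Bun_A]$.

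\begin{theorem}
\label{main}
The roots of $\check G_X$ which lie in $\Fc$ form a positive system $\check R_X^+$. The monodromy on $\Psi(\IC_M)$ is unipotent, and there is an $\Fsl_2$-equivariant isomorphism
$$\gr \Psi(\IC_M) \ \cong \ \bigoplus_{\lambda \in \Fc} \bar f_{\lambda,*} \Bigl( \IC_{\barBun_{P^-}} \underset{\Bun_A}{\boxtimes} \CF^\lambda(E) \Bigr) \, .$$
Here $E$ does not depend on the curve, and
$$E_+^\mu = \begin{cases} V \oplus S_+^\mu & \text{if } \mu \in \check R_X^+, \\ S_+^\mu & \text{otherwise,} \end{cases} \qquad\qquad E_-^\mu = S_-^\mu \, ,$$
where $\Fsl_2$ acts trivially on $S_X = \bigoplus S_\pm^\mu$.
\end{theorem}

The following description of the roots involves neither Hecke functors nor a tensor structure. It follows from the theorem by taking the part along the diagonal $C \subset \CA^\lambda$.

\begin{corollary}
An element $\lambda \in \Fc \smallsetminus \{0\}$ is a root of $\check G_X$ if and only if $N$ is non-zero on the part of $\gr \Psi(\IC_M)$ along the locus where the defect is $\lambda$ times a single point. The monodromy on $\Psi(\IC_M)$ is trivial if and only if $\check G_X$ is a torus.
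\end{corollary}

\section{Proofs I --- Local models}
\label{local}

The constructions of Subsections \ref{construction}--\ref{strata} adapt those of \cite{BFGM}, \cite{Sch3}, and \cite{SW}.

\subsection{Construction of local models}
\label{construction}

Let $\CY$ classify a point $t \in \BA^1$, an $AU$-bundle on $C$, and a section of the associated $\CX_t$-bundle which generically lies in $\CX^\circ$. Let $\CY_x$ be the version with a pole at $x$. We write $Y$ and $Y_x$ for the fibers over $1$. Types, and the sheaves $\IC^\theta$, are defined on $Y_x$ as on $M_x$. The defect-free locus of $\CY$ is smooth over $\BA^1$, since the relative tangent complex of $\CX^\bullet/AU$ pulls back to a torsion sheaf on $C$.

The map $\CX \to \overline A$ induces maps $\pi : \CY^\lambda \to \CA^\lambda$ and $\pi : \CY_x^\lambda \to \CA_x^\lambda$. Away from the divisor and from $x$, the section trivializes the bundle. A point of $\CY_x$ is therefore the same as its restriction to the formal neighborhood of these finitely many points of $C$. As for Zastava spaces, the loci in $\CY_x^\lambda$ with bounded pole are schemes of finite type, and we have:

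\begin{itemize}
\item[(Y1)] Over the locus of disjoint divisors, the pullback of $\CY^{\lambda + \mu}$ along $\add$ is $\CY^\lambda \times_{\BA^1} \CY^\mu$. The same holds for $\CY_x^{\lambda + \mu}$ and $\CY_x^\lambda \times_{\BA^1} \CY^\mu$ if the second divisor also avoids $x$.
\item[(Y2)] Let $C \to C'$ be \'etale at a point $c$. Then, near the divisor $\lambda c$, the local model for $C$ is the pullback of the local model for $C'$. If $c = x$, the same holds for $\CY_x$, compatibly with types.
\end{itemize}

By (Y2) and the action of translations of the affine line, no component of $Y$ lies over the divisors which contain $x$. Thus $\IC^0 = \IC_Y$, and under (Y1) the sheaf $\IC^\theta$ becomes $\IC^\theta \boxtimes \IC^0$.

\subsection{Relation to the global degeneration}
\label{interplay}

Let $\CY_P \subset \CM_x \times_{\Bun_G} \Bun_P$ be the open substack where the section generically lies in $\CX^\circ$. It maps to
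$$\CA_L \ = \ \CA_x \underset{\Bun_A}{\times} \Bun_L \, ,$$
which is smooth over $\CA_x$. The fiber of $\CY_P$ over a pair $(D, F_L)$ depends only on the restriction of $F_L$ to the formal neighborhood of $D \cup x$. If the degree and the order of the pole are bounded, a fixed infinitesimal neighborhood suffices.

Let $\widetilde\CY \to \CY_P$ parametrize isomorphisms, over this neighborhood, between $F_L$ and the $L$-bundle induced from $\CO(-D)$, which lift the given isomorphism of $A$-bundles. This is a torsor under a group of jets of $L_0$, so it is smooth with connected fibers. We obtain maps
$$\CM_x \ \xleftarrow{\ p\ } \ \widetilde\CY \ \xrightarrow{\ r\ } \ \CY_x$$
over $\BA^1$ which respect types and defects. The map $r$ is smooth and surjective. The map $p$ is smooth wherever the $P$-bundle satisfies $H^1(C, \gp) = 0$.

This open locus surjects onto $\CM_x$. Indeed, let $c$ be a point at which the given section lies in $\CX^\bullet$. By \cite{DS} there is a $P$-reduction with $H^1(C, \gp(-c)) = 0$, and a general deformation of it places the section in $\CX^\circ$ at $c$.

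On this locus the pullbacks of $\IC^\theta$ under $p$ and $r$ agree, and so do the pullbacks of $\Psi(\IC^\theta)$. In particular $\IC^0 = \IC_M$.

\subsection{Stratification of the special fiber}
\label{strata}

For $\beta \in \Lambda_P^{pos}$ let $Z^\beta \to C^\beta$ be the Zastava space of $\barBun_{P^-}$. It classifies points of $\barBun_{P^-}$ with a generically transversal $U$-reduction whose divisor of non-transversality has degree $\beta$. Let ${}_0Z^\beta$ be the smooth open part lying over $\Bun_{P^-}$. It is irreducible; for the affine line it is the space of based maps to a flag variety, cf. \cite{KP}. The stack $\barBun_{P^-}$ is, locally in the smooth topology and compatibly with its map to $\Bun_A$, the product of a Zastava space and $\Bun_A$; see \cite[Sec. 3]{BFGM}.

Base change of the maps $\bar f_\mu$ gives finite maps
$$\bar f_{\beta,\mu} : \ Z^\beta \mathbin{\tilde\times} \CA_x^\mu \ \longrightarrow \ \CY_{x,0}^{\bar\beta + \mu} \, .$$
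The tilde indicates a twist by an $A$-bundle, which is locally trivial over $C^\beta \times \CA_x^\mu$. The images of the spaces ${}_0Z^\beta \mathbin{\tilde\times} \CA_x^\mu$ stratify the special fiber. We call a point of such a stratum \emph{separated} if its divisor of non-transversality avoids both $x$ and the defect.

The stratum with $\beta = 0$ is the \emph{locus of maximal defect}. It is the image of a section $s : \CA_x^\mu \to \CY_x^\mu$ of $\pi$. The preimage of this locus under $\bar f_{\beta,\mu}$ is $C^\beta \times \CA_x^\mu$, embedded by the usual section of $Z^\beta \to C^\beta$.

\subsection{Two contractions}
\label{contractions}

In this subsection $C = \mathbb{P}^1$ with coordinate $z$, the point $x$ is $0$, and all divisors are supported on the affine line.

\subsubsection{Coordinates}
Let $A_1 \subset A[[z^{-1}]]$ and $U_1 \subset U[[z^{-1}]]$ be the kernels of evaluation at $\infty$. Given a point of $\CY_x^\lambda$, there is a unique trivialization of its $AU$-bundle over the affine line in which the section has the expansion
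$$y(z) \ = \ x_0(t) \, z^\lambda \, a \, u \, , \qquad a \in A_1 \, , \ \ u \in U_1 \, ,$$
at infinity. This follows from the decomposition $U((z^{-1})) = U_1 \cdot U[z]$. Conversely, a triple $(t,a,u)$ arises in this way if and only if $y$ is a Laurent polynomial. Hence each locus with bounded pole is a closed subscheme of $\BA^1 \times A_1 \times U_1$, and in particular is affine. The map $\pi$ records $a$.

The first contraction is the one used in \cite{Sch2} and \cite{SW}.

\begin{lemma}
\label{first contraction}
There is an isomorphism $s^* \Psi(\IC^\theta) \cong \pi_* \IC^\theta$ which respects weights. The monodromy acts trivially on the stalks of the left hand side.
\end{lemma}

\begin{proof}
The action $c \cdot (y,t) = (y \gamma(c)^{-1}, ct)$ of $\BG_m$ on $\CX$ induces the action
$$c \cdot (t,a,u) \ = \ (ct, \, a, \, \gamma(c) u \gamma(c)^{-1}) \, .$$
It preserves $\pi$ and the types, and it contracts $\CY_x^\lambda$ onto the image of $s$. Hence the pushforward of our constant family to $\CA_x^\lambda \times \BG_m$ is the constant family with fiber $\pi_* \IC^\theta$. Base change and restriction give monodromy-equivariant maps
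$$\pi_* \IC^\theta \ \longrightarrow \ \pi_* \Psi(\IC^\theta) \ \longrightarrow \ s^* \Psi(\IC^\theta)$$
of complexes of mixed Hodge modules, with trivial monodromy on the source.

We check on stalks that the composite is an isomorphism. Embed the support equivariantly into the product of $\CA_x^\lambda$ and a representation of $\BG_m$ with positive weights. On this representation choose a proper continuous semialgebraic function $\varrho \geq 0$ with $\varrho(c \cdot y) = |c| \varrho(y)$. The sets $\{ \pi \in O, \ \varrho < \varepsilon \}$, for small balls $O$ around a divisor $D$, form a basis of neighborhoods of $s(D)$. The action identifies the fiber over $t \neq 0$ of such a set with the subset $\{ \pi \in O, \ \varrho < \varepsilon / |t| \}$ of $Y_x^\lambda$. For small $t$, semialgebraic triviality shows that $\IC^\theta$ has the same cohomology on this subset as on $\pi^{-1}(O)$. Shrinking $O$ and $\varepsilon$ proves the claim.
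\end{proof}

The second contraction exists only for negative degrees. It is modeled on the contraction of the slices in the affine Grassmannian by loop rotation; compare \cite{BFN}.

\begin{lemma}
\label{second contraction}
Let $\theta$ and $\mu$ be negative. The stalk of $\pi_* \IC^\theta$ at the divisor $\mu x$ is pure of weight $0$, and it equals the stalk of $\IC^\theta$ at the point $x_0 z^\mu$ of $Y_x^\mu$. If $\mu \neq \theta$, it lies in strictly negative degrees. If $\mu = \theta$, it is either $\BC$ in degree $0$, or it is non-zero and lies in strictly negative degrees.
\end{lemma}

\begin{proof}
Choose a lift $\tilde\mu$ as in Subsection \ref{types}, and $k > 0$ such that $k \tilde\mu$ is integral. Let $c \in \BG_m$ act on $Y_x^\mu$ by $y(z) \mapsto y(c^{-k} z) \, c^{k \tilde\mu}$. As $T \cap L_0$ fixes $x_0$, this action preserves the normal form above. It also preserves types.

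The action has weight $kn$ on the coefficient of $z^{-n}$ in $a$, and weight $k(n - \langle \alpha, \tilde\mu \rangle)$ on the coefficient of $z^{-n}$ in the $\alpha$-component of $u$. All these weights are positive. The action therefore contracts $Y_x^\mu$ to $x_0 z^\mu$, and it contracts $\CA_x^\mu$ to $\mu x$. Both stalks in the statement are thus equal to $H^*(Y_x^\mu, \IC^\theta)$. A stalk of an IC-sheaf has weights $\leq 0$, and its global cohomology has weights $\geq 0$. This proves purity.

The stalk of an IC-sheaf lies in strictly negative degrees, except at an isolated point of the support, where it is $\BC$. An isolated point of the support of $\IC^\theta$ has type $\theta$, while $x_0 z^\mu$ has type $\mu$. Finally, $x_0 z^\theta$ does lie in the support.
\end{proof}

\section{Proofs II --- The nearby cycles theorem}
\label{proof}

Throughout this section $\theta$ is either $0$ or special.

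\subsection{Reduction to the maximal defect locus}

Let $\CF_\theta^\mu$ be the part of $\gr \Psi(\IC^\theta)$ along the locus of maximal defect in $\CY_x^\mu$. It is a semisimple perverse sheaf on $\CA_x^\mu$. By Subsection \ref{types} it vanishes unless $\mu \in \theta + \Fc$. All isomorphisms in this subsection and the next commute with $\Fsl_2$ and with the semisimple part of the monodromy.

\begin{proposition}
\label{reduction}
\textup{(a)} On $\CY_{x,0}^\lambda$ we have
$$\gr \Psi(\IC^\theta) \ \cong \ \bigoplus_{\bar\beta + \mu = \lambda} \bar f_{\beta,\mu,*} \bigl( \IC_{Z^\beta} \mathbin{\tilde\boxtimes} \CF_\theta^\mu \bigr) \, .$$
\textup{(b)} On $\CM_{x,0}$ we have
$$\gr \Psi(\IC^\theta) \ \cong \ \bigoplus_\mu \bar f_{\mu,*} \Bigl( \IC_{\barBun_{P^-}} \underset{\Bun_A}{\boxtimes} \CF_\theta^\mu \Bigr) \, .$$
\end{proposition}

\begin{proof}
Let $\delta$ be the sum of the coroots of $U$. It is central in $L$ and positive on the roots of $U$.

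(a) We first show that a general point $y$ of the support of a constituent is separated. By (Y1) we may add to $y$ a disjoint point of ${}_0Z^{n\delta}$. The family is smooth at that point, so \'etale locally this replaces the constituent by its external product with a constant sheaf. It does not affect separatedness.

Let $D'$ be the reduced divisor formed by $x$ and the support of the defect. For $n \gg 0$ we can lift the new point to a point $\tilde y$ of $\widetilde\CY$ with $H^1(C, \gp(-D')) = 0$. To see this, take the $L$-bundle to be induced from a $T$-bundle, in such a way that $\gp$ is filtered by line bundles of degrees $n \langle \alpha, \delta \rangle + O(1)$, where $\alpha$ runs over the roots of $U$.

Near $\tilde y$ the nearby cycles are then a smooth pullback under $p$. So the support of our constituent contains a neighborhood of $\tilde y$ in its fiber under $p$. The vanishing of $H^1$ also shows that evaluating the $P$-reduction at the points of $D'$ is a smooth map on this neighborhood. A general point of the neighborhood is therefore transversal to the $P^-$-reduction along $D'$, which proves the claim.

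Near a separated point of the stratum indexed by $(\beta,\mu)$, property (Y1) identifies the family with $\CY^{\bar\beta} \times_{\BA^1} \CY_x^\mu$. The first factor is defect-free at this point, and the stratum corresponds to ${}_0Z^\beta \times s(\CA_x^\mu)$. Hence, on the separated locus, the part of $\gr \Psi(\IC^\theta)$ along the stratum is the pullback of $\CF_\theta^\mu$. The sheaf $\IC_{Z^\beta} \mathbin{\tilde\boxtimes} \CF_\theta^\mu$ is the intermediate extension of this pullback, and $\bar f_{\beta,\mu}$ is finite. This proves (a).

(b) Let $K$ be the part of $\gr \Psi(\IC^\theta)$ along the stratum $\Bun_{P^-} \times_{\Bun_A} \CA_x^\mu$. It suffices to show that $K$ is the pullback of $\CF_\theta^\mu$. By (a) and Subsection \ref{interplay}, this holds locally in the smooth topology. The map $\Bun_{P^-} \to \Bun_L$ is an iterated torsor under vector bundle stacks, so $K$ descends to $\CA_L$.

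We work over one component of $\Bun_L$. Since $L_0$ is connected, the fibers of $\CA_L \to \CA_x^\mu$ are then connected. Let $\mathcal U \subset \widetilde\CY$ be the locus of separated points with $H^1(C,\gp) = 0$ in the stratum indexed by $(n\delta, \mu)$. The $P^-$-reduction defines a smooth map $\mathcal U \to \CA_L$. Its non-empty fibers are connected, since they are torsors under jets of $L_0$ over open subsets of twisted forms of ${}_0Z^{n\delta}$. For $n \gg 0$ its image meets every fiber of $\CA_L \to \CA_x^\mu$: use reductions induced from a pair of generically transversal Borel reductions of relative degree $n\delta$.

By (a), the pullbacks of $K$ and of $\CF_\theta^\mu$ to $\mathcal U$ are isomorphic. Smooth pullback with connected fibers is fully faithful on perverse sheaves, so the isomorphism descends to the image of $\mathcal U$. Both sheaves are intermediate extensions from this fiberwise dense open substack, and (b) follows.
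\end{proof}

\subsection{Factorization and monodromy}

We write $\CF^\lambda = \CF_0^\lambda$, which is a sheaf on $\CA^\lambda$. Let $H_\theta^\nu$ be the part of $\CF_\theta^\nu$ along the point $\nu x$. It is a finite-dimensional representation of $\Fsl_2$.

\begin{proposition}
\label{factorization}
\textup{(a)} There is a graded representation $E$ of $\Fsl_2$, independent of the curve, such that $\CF^\lambda \cong \CF^\lambda(E)$ for all $\lambda$.

\textup{(b)} The sheaf $\CF_\theta^\lambda$ is the sum over $\nu$ of the pushforwards of $H_\theta^\nu \otimes \CF^{\lambda - \nu}$ under the maps $D \mapsto \nu x + D$.
\end{proposition}

\begin{proof}
(a) Let $\CE^\lambda$ be the part of $\CF^\lambda$ along the diagonal $C \subset \CA^\lambda$. On the affine line it is invariant under translations, and so it is a constant sheaf $E^\lambda[1]$. By (Y2), an \'etale coordinate on an open subset of any curve identifies $\CE^\lambda$ with $E^\lambda[1]$ there. Two coordinates $z$ and $z'$ at a point are members of the family $(1-u)z + uz'$, which consists of coordinates for all but at most one $u \in \BC$. The identification of stalks is locally constant in $u$, so it does not depend on the coordinate. Thus $\CE^\lambda = E^\lambda[1]$ on every curve.

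Decomposing $\IC_Y$ according to the parity of the dimension of the components gives $E^\lambda = E_+^\lambda \oplus E_-^\lambda$. By (Y1) and Subsection \ref{nearby}, the sheaves $\CF^\lambda$ factorize. Hence the part of $\CF^\lambda$ along the stratum of divisors $\sum_{i=1}^n \lambda_i c_i$ with distinct $c_i$ pulls back to the constant sheaf $(\bigotimes E^{\lambda_i})[n]$ on the disjoint locus of $C^n$.

For components of dimensions $d$ and $d'$, the factorization isomorphism of IC-sheaves commutes with the exchange of the factors up to the sign $(-1)^{dd'}$. The two shifts $[1]$ contribute one further sign. The descent datum from $C^n$ is therefore alternating on each $E_+^\mu$ and symmetric on each $E_-^\mu$. Taking intermediate extensions gives $\CF^\lambda(E)$.

(b) Stratify $\CA_x^\lambda$ by the coefficient $\nu$ at $x$. By (Y1), the part of $\CF_\theta^\lambda$ along such a stratum is the restriction of $H_\theta^\nu \otimes \CF^{\lambda - \nu}$ to the divisors which avoid $x$. By (a), the sheaf $\CF^{\lambda - \nu}$ is the intermediate extension of this restriction.
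\end{proof}

\subsection{The contribution of the pole}

\begin{proposition}
\label{pole}
Let $\theta$ be special. Then $\IC_\bullet^\theta$ occurs in a Hecke transform of $\IC_\bullet^0$. The Lefschetz-$\Fsl_2$ acts trivially on $H_\theta^\nu$, and $\dim H_\theta^\nu = m_\theta(\nu)$.
\end{proposition}

\begin{proof}
Following \cite{GN}, call a perverse sheaf on $\CM_{x,0}$ \emph{bad} if, at the generic point of the support of each of its constituents, the defect has a point other than $x$ in its support. By Propositions \ref{reduction} and \ref{factorization}, the $H_\theta^\nu$ are the multiplicity spaces of those constituents of $\gr \Psi(\IC^\theta)$ which are not bad.

\smallskip
\emph{Step 1. Let $K$ be a subquotient of $\Psi(\IC^0)$ which vanishes on the defect-free locus. Then the perverse cohomology sheaves of $K * W$ are bad.}

It suffices to treat $K = \bar f_{\lambda,*}(\IC_{\barBun_{P^-}} \boxtimes_{\Bun_A} \CF^\lambda)$ with $\lambda \neq 0$. Allow poles at $x$ in $\barBun_{P^-}$ as well. The map $\bar f_\lambda$ remains finite on loci with bounded pole and commutes with Hecke modifications. Thus $K * W$ is the pushforward of
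$$K' \ = \ (\IC_{\barBun_{P^-}} * W) \underset{\Bun_A}{\boxtimes} \CF^\lambda \, .$$
By the local product structure recalled in Subsection \ref{strata}, the sheaf $\IC_{\barBun_{P^-}}$ is universally locally acyclic over $\Bun_A$. So is its Hecke transform, and so are the perverse direct summands of that transform.

Forming $\boxtimes_{\Bun_A}$ with such a summand is t-exact, and it commutes with $!$- and $*$-extensions from open subsets of $\CA^\lambda$. It therefore commutes with intermediate extension. Now $\CF^\lambda$ is the intermediate extension from the divisors which avoid $x$, and $K'$ is semisimple by the decomposition theorem. Hence every constituent of $K'$ lies generically over such divisors. Since $\lambda \neq 0$, its pushforward is bad.

\smallskip
\emph{Step 2. The sheaf $\IC^\theta$ occurs in a Hecke transform of $\IC^0$.}

We write $\theta$ also for an integral lift as in Subsection \ref{types}. Consider the modifications which replace a germ $y$ at $x$ by $y g z^\theta$ with $g \in G[[z]]$, and let $W$ be the corresponding irreducible representation. If $y$ has type $0$ and $g$ is general, then $yg \in x_0 P[[z]]$. Since $z^{-\theta} P[[z]] z^\theta \subset G[[z]]$, the modified germ has type $\theta$. Conversely, every point of type $\theta$ is such a modification of a point of type $0$.

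The closure of this correspondence over $M$ thus maps properly onto the closure of the locus of type $\theta$. By the decomposition theorem, $\IC^\theta$ occurs in the perverse cohomology of $\IC^0 * W$. The modifications change nothing away from $x$. So $\IC_\bullet^\theta$ occurs in $\IC_\bullet^0 * W$, and $\IC_\partial^\theta$ occurs in $\IC_\partial^0 * W$.

\smallskip
\emph{Step 3. Conclusion.}

We have $\Psi(\IC^0 * W) = \Psi(\IC^0) * W$. The operator $N$ on this complex factors through $K * W$, where $K$ is the image of $N$ on $\Psi(\IC^0)$. The defect-free locus is smooth over $\BA^1$, so $K$ vanishes there.

By Steps 1 and 2 and the exactness of $\Psi$, the operator $N$ on $\Psi(\IC^\theta)$ becomes zero in the quotient of the category of perverse sheaves by the bad ones. Exact functors preserve monodromy filtrations. Hence $\gr_w \Psi(\IC^\theta)$ is bad for $w \neq 0$, and $H_\theta^\nu$ is a trivial representation.

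Finally, $\Psi(\IC_\partial^0)$ also vanishes on the defect-free locus. So $\Psi(\IC_\partial^\theta)$ is bad, and only $\IC_\bullet^\theta$ contributes to $H_\theta^\nu$.
\end{proof}

\subsection{Stalks of nearby cycles}

It remains to determine $E$. As $E$ does not depend on the curve, we work in the setting of Subsection \ref{contractions} from now on.

\subsubsection{Generating series}
For a mixed complex $K$ on $\CA_x$ put
$$\langle K \rangle \ = \ \sum_{\lambda, i, w} (-1)^i \dim \gr^W_w H^i(K_{\lambda x}) \ v^w e^\lambda \, ,$$
where $\gr^W$ refers to the weight filtration. Let $\mathcal R$ be the ring of formal series in the $e^\lambda$, for $\lambda \in \Fc$, with coefficients in $\BZ[v^{-1}]$.

Let $I$ be the analogous series formed from the stalks of the sheaves $\IC_{Z^\beta}$ at the points $\beta x$ of the sections, placed in degree $\bar\beta$. For $\beta \neq 0$ such a stalk lies in negative degrees, and its weights are at most its degrees. Hence
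\begin{equation}
\label{I}
I \ \in \ 1 + v^{-1} \mathcal R \, .
\end{equation}

Let $E_{\pm,w}^\mu$ be the subspace of $E_\pm^\mu$ of Cartan weight $w$. It contributes to the stalk of $\CE^\mu$ in degree $-1$ and in weight $w - 1$. By Proposition \ref{factorization}(a), the series $F = \langle \bigoplus \CF^\lambda \rangle$ is given by
\begin{equation}
\label{F}
F \ = \ \prod_{\mu, w} \frac{(1 - v^{w-1} e^\mu)^{\dim E_{+,w}^\mu}}{(1 + v^{w-1} e^\mu)^{\dim E_{-,w}^\mu}} \, .
\end{equation}

\begin{lemma}
\label{identity}
Put $m_0 = 1$. Then $\langle \pi_* \IC^\theta \rangle = m_\theta \cdot F \cdot I$, and the monodromy on $\Psi(\IC^\theta)$ is unipotent.
\end{lemma}

\begin{proof}
By Lemma \ref{first contraction}, the left hand side equals $\langle s^* \gr \Psi(\IC^\theta) \rangle$. By Proposition \ref{reduction}(a) and base change for the finite maps $\bar f_{\beta,\mu}$, this equals $\langle \bigoplus \CF_\theta^\lambda \rangle \cdot I$. By Propositions \ref{factorization}(b) and \ref{pole} we have $\langle \bigoplus \CF_\theta^\lambda \rangle = m_\theta F$. Here it is essential that $H_\theta^\nu$ has weight $0$.

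The same computation can be made on each generalized eigenspace of the monodromy. By Lemma \ref{first contraction} and the invertibility of $I$, the eigenspace of $\bigoplus \CF_\theta^\lambda$ for an eigenvalue $\zeta \neq 1$ has generating series zero.

Take $\theta = 0$, and suppose that $\mu$ is minimal such that some $\zeta \neq 1$ occurs on $E^\mu$. Then only $E^\mu$ contributes to the coefficient of $e^\mu$ in the series for $\zeta$, and all its contributions have the same sign. This is a contradiction. So the monodromy is unipotent on $E$. For special $\theta$, the invertibility of $F$ now shows that it is unipotent on all $H_\theta^\nu$ as well.
\end{proof}

In particular, it does not matter whether Theorem \ref{GN} is read with full or with unipotent nearby cycles.

\subsection{The diagonal locus}

We come to the main step.

\begin{proposition}
\label{denominator}
The roots of $\check G_X$ in $\Fc$ form a positive system $\check R_X^+$, and
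$$F \ \in \ \prod_{\check\alpha \in \check R_X^+} (1 - e^{\check\alpha}) \ + \ v^{-1} \mathcal R \, .$$
\end{proposition}

\begin{proof}
Let $\theta$ be special. The character $m_\theta$ is supported on $\theta + \Fc$. By Lemma \ref{identity}, the coefficient of $e^\theta$ in $\langle \pi_* \IC^\theta \rangle$ is the integer $m_\theta(\theta)$. By Lemma \ref{second contraction}, this coefficient is either $1$ or a non-zero element of $v^{-1}\BZ[v^{-1}]$. Hence $m_\theta(\theta) = 1$. As $\Fc$ is strictly convex, $\theta$ is an extremal weight of the irreducible representation with character $m_\theta$.

Now choose a special $\theta$ which is regular for $\check G_X$. Let $\check R_X^+$ be the positive system for which it is antidominant. Then $m_{n\theta}$ is the irreducible character with lowest weight $n\theta$. For $\check\alpha \in \check R_X^+$ the element $\theta + \check\alpha$ occurs in $m_\theta$, so that $\check\alpha \in \Fc$. This proves the first assertion.

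Fix $\lambda \in \Fc$, and consider only the monomials $e^\mu$ with $0 \leq \mu \leq \lambda$. For $n \gg 0$ the Weyl character formula gives, on these monomials,
$$e^{-n\theta} \, m_{n\theta} \ = \ \prod_{\check\alpha \in \check R_X^+} (1 - e^{\check\alpha})^{-1} \, .$$
For $n \gg 0$ all the elements $n\theta + \mu$ are also negative. Lemma \ref{second contraction} then shows that $e^{-n\theta} \langle \pi_* \IC^{n\theta} \rangle$ agrees on these monomials with an element of $1 + v^{-1}\mathcal R$. Lemma \ref{identity} and \eqref{I} now give the assertion for the coefficient of $e^\lambda$.
\end{proof}

One more constraint is needed to fix the parities. It reflects the classical fact that an even-sized Jordan block of an orthogonal transformation occurs with even multiplicity.

\begin{lemma}
\label{parity}
The dimension of $E_{-,1}^\mu$ is even.
\end{lemma}

\begin{proof}
Let $K$ be the sum of the IC-sheaves of the odd-dimensional components of $Y^\mu$. Its Verdier self-duality is a skew-symmetric pairing with values in the dualizing complex. It induces a perfect skew-symmetric pairing on $\Psi(K)$ which is invariant under the monodromy. So $N$ is anti-self-adjoint.

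The pairing puts $\gr_1$ and $\gr_{-1}$ in duality, and $N : \gr_1 \to \gr_{-1}$ is an isomorphism. Therefore $(u,u') \mapsto (u, Nu')$ is a perfect symmetric pairing on $\gr_1 \Psi(K)$. It restricts to a perfect pairing on the summand supported on the diagonal, which is $E_{-,1}^\mu \otimes \BC_C[1]$. The self-duality of $\BC_C[1]$ is skew-symmetric. Hence $E_{-,1}^\mu$ carries a non-degenerate skew-symmetric form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{reduction}(b), \ref{factorization}(a), and \ref{denominator} and Lemma \ref{identity}, only the description of $E$ remains to be proved.

Suppose that $E^\mu$ has a Cartan weight $w \geq 2$, and choose $\mu$ minimal with this property. The factors of \eqref{F} indexed by elements smaller than $\mu$ lie in $\mathcal R$. So the coefficient of $v^{w-1} e^\mu$ in $F$ is $-\dim E_{+,w}^\mu - \dim E_{-,w}^\mu$, which is non-zero. This contradicts Proposition \ref{denominator}. Hence each $E_\pm^\mu$ is the sum of a trivial representation $S_\pm^\mu$ and of some number $n_\pm^\mu$ of copies of $V$.

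Setting $v^{-1} = 0$ in \eqref{F} and in Proposition \ref{denominator} gives
$$\prod_\mu \frac{(1 - e^\mu)^{n_+^\mu}}{(1 + e^\mu)^{n_-^\mu}} \ = \ \prod_{\check\alpha \in \check R_X^+} (1 - e^{\check\alpha}) \, .$$
We claim that $n_-^\mu = 0$, and that $n_+^\mu$ is $1$ for $\mu \in \check R_X^+$ and $0$ otherwise. Assume this for all elements smaller than $\mu$, and cancel the corresponding factors. Comparing the coefficients of $e^\mu$ shows that $n_+^\mu + n_-^\mu$ is $1$ if $\mu \in \check R_X^+$, and $0$ if not. By Lemma \ref{parity} the number $n_-^\mu$ is even, so it vanishes. This proves the claim and the theorem.
\end{proof}

\subsection{A question regarding the remaining generators}

Taking $\theta = 0$ in Lemma \ref{identity} and inserting the result into \eqref{F} gives the Euler product mentioned in the introduction.

\begin{corollary}
The stalks of $\Psi(\IC_Y)$ at the points $s(\lambda x)$ have the generating series
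$$I \cdot \prod_{\check\alpha \in \check R_X^+} (1 - e^{\check\alpha})(1 - v^{-2} e^{\check\alpha}) \cdot \prod_\mu \frac{(1 - v^{-1} e^\mu)^{\dim S_+^\mu}}{(1 + v^{-1} e^\mu)^{\dim S_-^\mu}} \, .$$
\end{corollary}

Suppose that $P = B$ and $\check G_X = \check G$. By \cite{BFGM}, the series $I$ then cancels the factors $1 - v^{-2} e^{\check\alpha}$. With $v = -q^{1/2}$, and for $S_+ = 0$, what remains has the form of the asymptotics of the basic function in \cite{SW}: a Weyl denominator times half of an $L$-factor at its central point. Together with the conjectures of \cite{BZSV}, this suggests the following, which we do not prove.

\begin{question}
Is $S_X$ always finite-dimensional and purely odd? Does $S_X \oplus S_X^*$ carry a natural symplectic action of $\check G_X$, in which the action of $\nX$ on $S_X$ is given by the extensions between $\gr_1 \Psi$ and $\gr_0 \Psi$?
\end{question}

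\end{document}
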